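\documentclass[12pt,twoside]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\scg}{scg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title{Short closed geodesics in manifolds of positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

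\begin{abstract}
We prove that every closed Riemannian $n$-manifold with scalar curvature at least 1 contains a nonconstant closed geodesic of length at most $Cn^{5/2}$, where $C$ is a universal constant. This confirms a conjecture of Gromov that was previously known for $n \le 3$. The proof combines the recent Urysohn width theorem for spectral scalar curvature with two new tools. One lengthens the paths that are hard to shorten, while keeping a weighted scalar curvature positive. The other is a curvature-free criterion for the existence of a short closed geodesic.

The criterion also bounds the length of the shortest closed geodesic in terms of the volume, provided that short loops contract to their base points through short loops.
\end{abstract}

\section{Introduction}

Does positive scalar curvature force a closed Riemannian manifold $M$ to contain a short closed geodesic? Let $\scg(M)$ be the least length of a nonconstant closed geodesic in $M$. M.~Gromov conjectured that $\Scal \ge 1$ implies $\scg(M) \le c(n)$, where $n = \dim M$. This is classical for surfaces, and Y.~Liokumovich, D.~Maximo and R.~Rotman proved it for $n = 3$ \cite{LMR}.

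The model case is the product of a round 2-sphere and a large flat torus. It is thin in two directions, and a sweepout of the thin factor by circles produces a short closed geodesic. It is now known that every manifold with $\Scal \ge 1$ is thin in two directions, in the sense of Urysohn width \cite{O1}. However, thinness alone does not supply sweepouts by short loops. O.~Alshawa and H.\,Y.~Cheng found 3-spheres of diameter and volume at most 1 in which every sweepout by a disk of loops contains a very long loop \cite{AC}. We show that a lower bound on scalar curvature gives enough additional control to overcome this difficulty.

\begin{theorem}[Main result]
\label{thm:main}
There is a universal constant $C$ such that every closed Riemannian manifold $M$ of dimension $n \ge 2$ with $\Scal \ge 1$ satisfies
\[
\scg(M) \le C n^{5/2}.
\]
\end{theorem}

\begin{remark}
We assume nothing about spin structures, the fundamental group, the Ricci curvature or the diameter. Round spheres show that the bound must grow at least linearly in $n$. Apart from standard material, the proof uses one outside result, Theorem~\ref{thm:width}, which comes from a recent preprint. The constant in that theorem does not enter our estimate.
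\end{remark}

The geodesic is found by a criterion that does not mention curvature. Throughout, $M$ is closed and connected and $n \ge 2$. Paths are rectifiable and are taken up to reparametrization. We write $|\alpha|$ for the length of $\alpha$ and $\bar\alpha$ for its reverse. We write $\alpha \sim_R \beta$ if there is a homotopy from $\alpha$ to $\beta$ with fixed endpoints, along which the length varies continuously and stays below $R$.

\begin{definition}
An \emph{$R$-system of tethers} along a path $\gamma$ is a subdivision $\gamma = \gamma_1 \dotsm \gamma_m$, in which constant pieces are allowed, together with paths $\theta_0, \dots, \theta_m$ such that $\theta_{i-1}\gamma_i \sim_R \theta_i$ for all $i$. If there is such a system with $\theta_0$ constant, then $\gamma$ is \emph{$R$-tethered} and $\theta_m$ is a \emph{final tether} of $\gamma$. When the metric $g$ must be specified we say \emph{$(g,R)$-tethered}.
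\end{definition}

In other words, one can walk along $\gamma$ while tied to $\gamma(0)$ by a rope of length $R$.

\begin{theorem}
\label{thm:criterion}
Suppose that $M^n$ has an open cover of multiplicity at most $n$ such that every path contained in a member of the cover is $R$-tethered in $M$. Then $\scg(M) \le 6(4n+3)R$.
\end{theorem}

This bears on the question behind \cite{AC}, also due to Gromov \cite{Gromov}, of whether $\scg(M)$ is bounded by a multiple of $\vol(M)^{1/n}$. We do not settle that question. We show that the bound can fail only if some short loops are hard to contract to their base points.

\begin{corollary}
\label{cor:volume}
There is a constant $c(n)$ with the following property. If every loop of length at most $c(n)\vol(M)^{1/n}$ is $\sim_S$ to a constant loop, then $\scg(M) \le 12(4n+3)S$.
\end{corollary}

\subsection{Min-max theory for families of loops}

Bounds on $\scg(M)$ were obtained under pinching assumptions by W.~Ballmann, G.~Thorbergsson and W.~Ziller \cite{BTZ}, and under positive Ricci curvature by Rotman \cite{Rotman} and H.-B.~Rademacher \cite{Rademacher}. In those settings long geodesics have large Morse index, which is false under a scalar curvature bound. A.~Nabutovsky and Rotman bounded $\scg(M)$ in terms of the diameter and the cost of contracting short loops \cite{NR}. Theorem~\ref{thm:criterion} localizes that principle and removes the diameter.

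We do not construct a sweepout parametrized by a disk. Instead we show that the fundamental class of $M$, viewed as a cycle of constant loops, cannot survive with real coefficients in the space of short loops modulo rotation. The model is T.~Goodwillie's theorem that the periodic equivariant homology of a free loop space depends rationally only on the fundamental group \cite{Goodwillie}. To keep track of lengths we use Chern--Simons forms of algebra cochains, in the manner of D.~Quillen \cite{Quillen}.

\subsection{Comparing our construction to earlier deformations of metrics}

Three recent preprints of OpenAI \cite{O1,O2,O3} enlarge a metric while keeping a weighted scalar curvature positive. We use the main theorem of \cite{O2}, whose proof rests on \cite{O1}.

\begin{theorem}[{\cite[Theorem 1.1]{O2}}]
\label{thm:width}
For each $n \ge 4$ there is a constant $C_n$ such that the following holds. Let $(M^n,h)$ be complete and connected, with $\int (4|d\phi|^2 + \Scal \phi^2) \ge \int \phi^2$ for all $\phi \in C_c^\infty(M)$. Then there is a continuous map from $M$ to a simplicial complex of dimension at most $n-2$ whose fibers have diameter at most $C_n$.
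\end{theorem}

Section~\ref{sec:construction} also adapts several ideas from \cite[Sections 2 and 3]{O1}. These are the use of a modified graph equation, a pressure that depends on the weight, a reserve of curvature that is quadratic in the weight, and the observation that losses proportional to a drop in trace telescope. The curvature identity behind them goes back to R.~Schoen and S.-T.~Yau \cite{SY}. We prove the versions that we need.

The deformations in those preprints separate distant subsets of $M$ or of its universal cover. This is not enough for us. In the examples of S.~Frankel and M.~Katz \cite{FK} and of Liokumovich \cite{Liokumovich}, on which \cite{AC} builds, the space is simply connected and has small diameter, yet there are long paths that cannot be shortened without first becoming much longer. We therefore stretch along the paths themselves, inside thin immersed neighborhoods. The new point is that a step which gains length $\eps$ can be confined to such a neighborhood with an error of $o(\eps)$ in the curvature, uniformly in the current metric.

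\section{The Construction of our Metrics}
\label{sec:construction}

For a metric $h$ and a smooth function $t$, put
\[
\D(h,t) = \Scal_h + 2\Delta_h t - |dt|_h^2, \qquad \dv_t X = \dv_h X - X(t).
\]
Let $u$ and $w \ge 0$ be smooth functions. Write $s = |du|_h$, and $\nu = \nabla u / s$ where $s > 0$. The \emph{stretch} of $(h,t)$ is the pair
\begin{equation}
\label{eq:stretch}
h' = h + (e^{2w} - 1)s^{-2}\,du^2, \qquad t' = t + w.
\end{equation}
It preserves the measure $e^{-t}\,d\vol_h$, and hence $\dv_t$. With $k = (1 - e^{-2w})^{1/2}$, we have
\begin{equation}
\label{eq:trace}
|du|_{h'} = se^{-w}, \qquad \tr_h h_0 - \tr_{h'} h_0 = k^2 |\nu|_{h_0}^2
\end{equation}
for any metric $h_0$. Let $J$ be the second fundamental form of the level sets of $u$, and let $\nabla^\top$ be the gradient along them.

\begin{lemma}
\label{lem:identity}
Let $P = \dv_t(k\nu)$. Where $s$ and $w$ are positive,
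\[
\D(h',t') - \D(h,t) \ge k^2|J|^2 + P^2 + 2k\,\nu(P) + \nu(k)^2 + 2\langle \nabla^\top \log s, \nabla^\top w\rangle - |\nabla^\top w|^2 .
\]
\end{lemma}

\begin{proof}
Let $h^\top$ be the metric of the level sets, $\Delta^\top$ its Laplacian, and $H = \tr J$. The Gauss equation and the variation formula for mean curvature give
\[
\Scal_h = \Scal_{h^\top} - |J|^2 - H^2 - 2\nu(H) - 2s\Delta^\top(1/s).
\]
Also $\Delta t = \Delta^\top t - \langle \nabla^\top \log s, \nabla^\top t \rangle + \nu(\nu t) + H\nu(t)$. Setting $\mathcal Q(X) = (\dv_t X)^2 + 2X(\dv_t X)$, we obtain
\[
\D(h,t) = \D(h^\top, t + \log s) - |\nabla^\top \log s|^2 - |J|^2 - \mathcal Q(\nu).
\]
The stretch fixes the first term on the right. It replaces $\log s$, $J$ and $\nu$ by $\log s - w$, $lJ$ and $l\nu$, where $l = e^{-w}$. For any function $c$,
\[
\mathcal Q(c\nu) = c^2 \mathcal Q(\nu) + 2\nu(c^2)\dv_t \nu + \nu(\nu(c^2)) - \nu(c)^2.
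\]
Since $k^2 + l^2 = 1$, this gives $\mathcal Q(\nu) - \mathcal Q(l\nu) = \mathcal Q(k\nu) + \nu(k)^2 + \nu(l)^2$, and the lemma follows.
\end{proof}

We will prescribe $P$ by means of the following pressure function. Fix
\[
A = 10^4, \qquad \beta = 1/(nA^2).
\]

\begin{lemma}
\label{lem:pressure}
There are a constant $T$ with $1/\beta \le T \le Cn^{3/2}$, where $C$ is universal, and a smooth function $F(x,t)$ on $(-\frac\pi2,\frac\pi2) \times [T,\infty)$ with the following properties. It is odd in $x$, and it tends to $\infty$ as $x \to \frac\pi2$, locally uniformly in $t$. With $G = 4FF_t + nF_t^2$, it satisfies
\begin{enumerate}
\item[(a)] $F_x \ge t/2$ and $G \le 5F_x$;
\item[(b)] $3AF_x + G \le \beta t^2$;
\item[(c)] $F^2 - 2FF_t - nF_t^2 \ge AF_x - t^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta' = \beta/(12A + 20)$, $B = 14(A+1)/\sqrt{\beta'}$ and $T = \max\{4B^2, (18n)^{3/2}\}$. We define $F$ as the inverse, in the first variable, of
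\[
X(F,t) = aY, \qquad a = \arctan(F/t), \quad Y = 1 - Bq^{-1/2}, \quad q = t + (1+F^2)^{1/3}.
\]
By symmetry we may assume $F \ge 0$. We have $\frac12 \le Y \le 1$, $0 \le q_F \le 1$, and
\[
X_F = \frac{tY}{t^2 + F^2} + \frac{aB}{2}q^{-3/2}q_F, \qquad X_t = -\frac{FY}{t^2+F^2} + \frac{aB}{2}q^{-3/2}.
\]
Thus $X$ increases from 0 to $\frac\pi2$, the inverse exists, and
\begin{equation}
\label{eq:Fx}
t/2 \le F_x \le 2t + 2F^2/t.
\end{equation}
The first term of $X_t$ has size at most $(F/t)X_F$. So does the second when $F \le t$, because then $a \le F/t$ and $X_F \ge 1/(4t)$. When $F \ge t$, the second term is at most $X_F/q_F \le 3F^{1/3}X_F$. Therefore
\[
|F_t| = |X_t|/X_F \le 3t^{-2/3}F \le F/(6n).
\]
So the left side of (c) is at least $F^2/2$, and (c) follows from \eqref{eq:Fx} since $T \ge 4A$. Moreover $nF_t^2 \le |FF_t|$ and $FF_t = -(FX_t)F_x \le F_x$, which gives (a).

If $F^2 \le \beta' t^3$, then $F_x \le 4\beta' t^2$ by \eqref{eq:Fx}, and (b) follows from (a). Otherwise $F \ge t$, so $a \ge \pi/4$, and $q \le 3(F^2/\beta')^{1/3}$. Then $FX_t \ge -1 + B\sqrt{\beta'}/14 = A$. Hence $G \le 3FF_t \le -3AF_x$, and (b) holds again.
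\end{proof}

Here is the basic step. Metrics on $M$ are pulled back to coverings without change of notation. It is essential that $\eps_0$ does not depend on $h$, $t$ or $f_0$.

\begin{proposition}
\label{prop:step}
Let $h_0$ be a metric on $M$, and let $\tilde O$ be the universal cover of a connected open set $O \subset M$ with free fundamental group. Let $Q \subset \tilde O$ be compact, and let $\rho \in C^\infty(\tilde O)$ satisfy $|d\rho|_{h_0} \le A$. There is $\eps_0 > 0$ such that the following holds for $0 < \eps < \eps_0$.

Suppose that $h \ge h_0$ and $t \ge T$ on $M$, and that $f_0 \in C^\infty(\tilde O)$ satisfies $|f_0| \le 40$ and $|df_0|_h \le 1$. Then there are $h' \ge h$ and $t' \ge t$ on $M$, and $u \in C^\infty(\tilde O)$, such that
\begin{equation}
\label{eq:progress}
|u - f_0 - \eps\rho| \le 2\eps \quad\text{and}\quad |du|_{h'} \le e^{200\eps} \qquad \text{on } Q,
\end{equation}
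and, on all of $M$,
\begin{equation}
\label{eq:loss}
\D(h',t') - t'^2 \ge \D(h,t) - t^2 - t'^2\Big(\frac{\tr_h h_0 - \tr_{h'} h_0}{2n} + \eps^{3/2}\Big).
\end{equation}
\end{proposition}

We now set up the equation for $u$. Choose smooth compactly supported functions $\chi_1, \chi_2, \chi_3 : \tilde O \to [0,1]$, independent of $\eps$, that equal 1 near $Q$, $\supp\chi_1$ and $\supp\chi_2$ respectively. Put
\[
f = \chi_2\,(f_0 + \eps\rho), \qquad \eta = \eps\chi_3^4, \qquad V = \{\chi_3 > 0\}.
\]
Call a smooth pair $(h,t)$ on $\tilde O$ \emph{admissible} if $h \ge h_0$, $t \ge T$ and $|df_0|_h \le 1$. Choose $\Lambda \ge 1$, independent of $f_0$ and $\eps \le 1/100$, so that $e^\Lambda \ge 2|df|_h + 4|d\eta|_h$ for all admissible pairs. Fix a smooth convex function $\Gamma(z)$ that equals 0 for $z \le 1$, equals $e^{-1/(z-1)}$ just to the right of 1, and equals $z-2$ for $z \ge 3$. Then
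\begin{equation}
\label{eq:Gamma}
z - 2 \le \Gamma \le \max\{z-1,0\}, \qquad |\Gamma - z\Gamma'| \le 3\Gamma', \qquad \Gamma' \le C\min\{\Gamma,1\}^{2/3}.
\end{equation}
From now on, the stretch by $u$ means \eqref{eq:stretch} with
\[
w = \lambda\,\Gamma\Big(\frac{\log s}{\lambda}\Big) + \frac{\eps^6 s^2}{1+s^2}, \qquad \lambda = (100\eps)^{\chi_1}\Lambda^{1-\chi_1}.
\]
Thus the stretch is negligible below the threshold slope $e^\lambda$, and the threshold rises as we leave $Q$. The quantities $h'$, $t'$, $k\nu$ and $k^2$ are smooth functions of the point and of $h$, $t$ and $du$, also at $du = 0$, where the stretch does nothing. The equation is
\begin{equation}
\label{eq:PDE}
\dv_t(k\nu) = j\,F(x,t) \quad\text{on } V, \qquad x = \frac{u-f}{\eta}, \quad j = \sqrt{k^2 + \eps^2},
\end{equation}
and it includes the requirement $|x| < \frac\pi2$. It is elliptic, because $k/s$ and $\partial k/\partial s$ are positive for all $s \ge 0$.

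\begin{lemma}
\label{lem:curvature}
Let $(h,t)$ be admissible, and let $u$ be a smooth solution of \eqref{eq:PDE} that vanishes outside $V$. If $\eps$ is small, then the stretch of $(h,t)$ by $u$ satisfies
\[
\D(h',t') - t'^2 \ge \D(h,t) - t^2 - t^2\Big(\frac{\tr_h h_0 - \tr_{h'} h_0}{2n} + C\eps^2|\log\eps|^6\Big).
\]
Neither $C$ nor the required smallness of $\eps$ depends on $h$, $t$ or $f_0$.
\end{lemma}

\begin{proof}
The claim is trivial in the interior of $\{du = 0\}$, so by continuity we may work at a point of $V$ with $s > 0$. Put $\xi = \nu(x)$. Since $P = jF$ and $\nu(j) = k\nu(k)/j$,
\[
P^2 + 2k\,\nu(P) + \nu(k)^2 = Z^2 + (j^2 - k^4/j^2)F^2 + 2jk\big(F_x\xi + F_t\,\nu(t)\big),
\]
where $Z = \nu(k) + k^2F/j$. Here $j^2 - k^4/j^2 \ge \eps^2$. Equation \eqref{eq:PDE} can be written as $k\nu(t) = kH + Z - (j + k^2/j)F$, and $(kH + Z)^2 \le n(k^2|J|^2 + Z^2)$. Completing the square gives
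\[
k^2|J|^2 + Z^2 + 2jkF_t\,\nu(t) \ge -nj^2F_t^2 - 2(j^2 + k^2)FF_t.
\]
Next, $\nabla^\top w = p\,\nabla^\top \log s + Y$, where $p = s\,\partial w/\partial s$ and $Y = (\Gamma - z\Gamma')\nabla^\top\lambda$, evaluated at $z = (\log s)/\lambda$. We have $p > 0$ and $\Gamma' \le p \le \frac32$. So the last two terms in Lemma~\ref{lem:identity} add up to at least
\[
-\frac{|Y|^2}{p(2-p)} \ge -\mathcal E, \qquad \mathcal E := 18\,\Gamma'\,|d\lambda|_{h_0}^2 \le C\,\Gamma'\lambda^2|\log\eps|^2.
\]
Together with Lemma~\ref{lem:pressure}(c), these estimates yield
\begin{equation}
\label{eq:basic}
\D(h',t') - \D(h,t) \ge \eps^2(AF_x - t^2) + 2jkF_x\xi - k^2G - \mathcal E.
\end{equation}

\emph{Case 1: $\log s \le \lambda$.} Here $\mathcal E = 0$, $k \le 2\eps^3\min\{s,1\}$ and $t'^2 - t^2 \le 3\eps^6 t$. Where $\chi_3 = 1$ we have $\xi \ge -C/\eps$. Elsewhere $f$ vanishes locally, so $s\xi \ge s(s - 2|d\eta|)/\eta \ge -|d\eta|^2/\eta \ge -C\eps$. In both situations $k\xi \ge -\eps$. Hence $2jkF_x\xi - k^2G \ge -5\eps^2F_x$, and the claim follows from \eqref{eq:basic}.

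In the remaining cases $\log s > \lambda$. Put $\mu = (s-1)/\eps$, so that $\mu \ge \lambda/\eps \ge 100$. Note that $w \le \log s$ by \eqref{eq:Gamma}. If $w \le 1$, then $k^2 \ge w/2$ and $t'^2 - t^2 \le 6tk^2$. If $w \ge 1$, then $k^2 \ge \frac12$ and $t'^2 - t^2 \le t(2w + w^2) \le 2t(s-1)$. Either way,
\begin{equation}
\label{eq:reserve}
t'^2 - t^2 \le k^2t\mu/8.
\end{equation}

\emph{Case 2: $\log s > \lambda$ and $\xi \ge \mu/2$.} By Lemma~\ref{lem:pressure}(a),
\[
2jkF_x\xi - k^2G \ge k^2F_x\xi \ge k^2t\mu/4.
\]
Half of this pays for \eqref{eq:reserve}. Put $\Gamma_* = \min\{\Gamma,1\}$. Since $\lambda\Gamma_* \le \min\{w,\Lambda\}$, the other half is at least $c\lambda^2\Gamma_*/\eps$, with $c > 0$ depending only on $\Lambda$. By \eqref{eq:Gamma} and Young's inequality,
\[
\mathcal E \le C\lambda^2\Gamma_*^{2/3}|\log\eps|^2 \le c\lambda^2\Gamma_*/\eps + C\eps^2|\log\eps|^6,
\]
and the claim follows.

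\emph{Case 3: $\log s > \lambda$ and $\xi < \mu/2$.} If $\chi_1 = 0$ at our point, then the choice of $\Lambda$ would give $\xi \ge s/(2\eta) \ge \mu/2$. So $\chi_1 > 0$, and nearby $\eta = \eps$ and $f = f_0 + \eps\rho$. With $b = |\nu|_{h_0} \le 1$, it follows that $\xi \ge \mu - Ab$. Therefore
\[
\xi \ge -A, \qquad b \ge 50/A, \qquad \mu \le 2A.
\]
The last inequality shows that $\lambda$ and $w$ are at most $2A\eps$. So $\mathcal E \le C\eps^2|\log\eps|^2$ and $t'^2 - t^2 \le 6tk^2 \le 6\beta t^2k^2$. Since $2jk \le 3k^2 + \eps^2$, Lemma~\ref{lem:pressure}(b) gives
\[
\eps^2AF_x + 2jkF_x\xi - k^2G \ge -k^2(3AF_x + G) \ge -\beta t^2k^2.
\]
Finally $7\beta k^2 \le k^2b^2/(2n)$, and \eqref{eq:trace} completes the proof.
\end{proof}

In the next lemma $\eps$ and $f_0$ are fixed, and the constants may depend on them.

\begin{lemma}
\label{lem:existence}
For each admissible $(h,t)$, equation \eqref{eq:PDE} has exactly one solution $u \in C^\infty(\tilde O)$ that vanishes outside $V$. Let $K'$ be a compact neighborhood of a compact set $K$. Then bounds on $h$, $t$ and all their derivatives on $K'$ alone imply bounds on all derivatives of $u$ on $K$, and a positive lower bound for $\frac\pi2 - |x|$ on $K \cap V$.
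\end{lemma}

\begin{proof}
Uniqueness follows from the maximum principle, as $F_x > 0$. For existence, embed a compact domain containing $\bar V \cup K'$ in its interior into a closed manifold. Extend $h$ and $t \ge T$ smoothly, and extend $f$, $\eta$ and $\lambda$ by the constants $0$, $0$ and $\Lambda$. On this closed manifold consider \eqref{eq:PDE} with $x = (u - \tau f)/(\eta + r)$, where $0 \le \tau \le 1$ and $0 < r \le \eps$. We prove two local estimates that are uniform in $\tau$ and $r$. In each, $\zeta$ is a cutoff function with values in $[0,1]$, and only the data near $\supp\zeta$ are used.

\emph{Height.} The functions $u_+ = \tau f + (\eta + r)(\frac\pi2 - \delta\zeta)$, for $0 < \delta < 1$, are bounded in $C^2$. A positive maximum of $u - u_+$ can only occur where $\zeta > 0$. There, ellipticity gives $\eps F(\frac\pi2 - \delta, t) \le jF(x,t) \le C$, which is false for small $\delta$. Arguing likewise from below, we get $|x| \le \frac\pi2 - \delta\zeta$. So $F$ and its derivatives are locally bounded along the solution.

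\emph{Gradient.} For large $s$, the function $k$ is smooth in the point $y$ and in $s^{-2}$, and it tends to 1. The equation then reads
\[
a_1\Delta u + a_2\nabla^2u(\nu,\nu) + a_0 = jF,
\]
where $a_1 = k/s$, $a_2 = \partial_s k - k/s$ and $a_0 = (\partial_yk - k\,dt)(\nu)$. For $i = 1,2$ we have $|a_i| + |\partial_ya_i| + s|\partial_sa_i| \le C/s$. Let $\mathcal L = a_1\Delta + a_2\nabla^2_{\nu,\nu}$ and $\omega = 1 + |\nabla\log s|$. Note that $\nabla^2u(\nu,\cdot) = ds$ and $|\nabla_\nu\nu| \le \omega$, and that $|\Delta u| \le Cs\omega$ by the equation. Differentiate the equation along $\nu$. The terms in which the derivative falls on $a_0$, $a_1$, $a_2$, $\nu$, $j$ or $t$ are all $O(\omega^2)$. Commuting derivatives gives $\nabla^2s \ge \nabla_\nu\nabla^2u - Csh$, and so
\[
\mathcal Ls \ge jF_x\,\nu(x) - C\omega^2 \ge cs - C\omega^2.
\]
Here we used $jF_x \ge \eps T/2$, and $\nu(x) \ge s - C$ for large $s$. At a maximum of $\zeta^2s$ we have $\omega \le C/\zeta$ and $\mathcal Ls \le C/\zeta^2$. Hence $\zeta^2s \le C$.

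The equation is now uniformly elliptic and in divergence form, so it has interior $C^{1,\alpha}$ estimates, and then Schauder estimates of all orders \cite[Theorems 13.1 and 6.17]{GT}. The latter deteriorate at most polynomially in $1/(\eta + r)$. The linearization has negative zeroth-order coefficient, and $u = 0$ is a solution for $\tau = 0$. The continuity method therefore gives a solution for $\tau = 1$. Letting $r \to 0$ along a subsequence, we obtain a solution $u$ of \eqref{eq:PDE} on $V$ with the same local bounds.

\emph{Decay at $\partial V$.} Let $\chi_3(y) = d > 0$ be small. Take a coordinate cube $|z_i| \le cd$ centered at $y$ on which $d/2 \le \chi_3 \le 2d$. There $f = 0$ and $|u| \le C_0d^4$. The function
\[
u_+ = C_0d^4\sum_i \frac{\cosh(d^{-3/2}z_i)}{\cosh(cd^{-1/2})}
\]
is at least $u$ on the boundary of the cube, and its first two derivatives are bounded by $Cd^{-3}u_+$. At a positive maximum of $u - u_+$, the left side of \eqref{eq:PDE} would be at most $Cd^{-3}u_+$ and the right side at least $c'd^{-4}u_+$. This is impossible for small $d$. Together with the same argument from below, we get $|u(y)| \le C\exp(-cd^{-1/2})$. Interpolating with the polynomial bounds shows that each derivative of $u$ is $O(\chi_3^m)$ for every $m$. So $u$ extends smoothly by zero, with the asserted bounds.
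\end{proof}

It remains to descend from $\tilde O$ to $M$. Many sheets of $V$ may lie over one point, and we let them act one after another.

\begin{proof}[Proof of Proposition~\ref{prop:step}]
The deck group of $\tilde O$ is free, so it has a left-invariant total order. Declare $y < y'$ if $y' = \sigma y$ for a deck transformation $\sigma > 1$. This orders each fiber totally, in a locally constant way.

Let $v$ be a smooth function supported in $\bar V$. Near a point of $M$ whose preimages in $\bar V$ are $y_1 < \dots < y_m$, stretch $(h,t)$ successively by the germs of $v$ at $y_1, \dots, y_m$. The stretch is trivial on sheets where $v$ vanishes, so this defines a smooth pair $(h^v,t^v)$ on $M$. Performing near each $y \in \tilde O$ only the stretches with $y_i < y$ defines an admissible pair $(h^v_<, t^v_<)$ on $\tilde O$. Let $\Psi(v)$ be the solution given by Lemma~\ref{lem:existence} for this pair. We claim that $\Psi$ has a fixed point.

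Let $m_0$ bound the number of points of $\bar V$ in a fiber. Let $W_i$ be the open set of points of $\tilde O$ that have at most $i$ predecessors in $\bar V$. Put $K_{m_0} = \bar V$. Given a compact set $K_i \subset W_i$, choose a compact neighborhood $K_i' \subset W_i$ of it, and let $K_{i-1}$ consist of the points of $\bar V$ that precede some point of $K_i'$. Then $K_{i-1}$ is a compact subset of $W_{i-1}$, and $K_{-1}$ is empty.

Bounds on all derivatives of $v$ on $K_{i-1}$ bound those of $(h^v_<,t^v_<)$ on $K_i'$. By Lemma~\ref{lem:existence}, they bound those of $\Psi(v)$ on $K_i$. By induction on $i$, we can choose constants $C_{i,l}$ so that $\Psi$ preserves the set of $v$ with $|\nabla^lv| \le C_{i,l}$ on $K_i$ for all $i$ and $l$. This set is convex and compact in $C^\infty$. The map $\Psi$ is continuous on it, by the estimates and the uniqueness in Lemma~\ref{lem:existence}. The Schauder--Tychonoff theorem gives a fixed point $u$.

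Take $(h',t') = (h^u,t^u)$. Lemma~\ref{lem:curvature} applies to each of the at most $m_0$ successive stretches over a point. Since $m_0$ does not depend on $\eps$, adding these inequalities gives \eqref{eq:loss} for small $\eps$. On $Q$ we have $|u - f| < \pi\eps/2$. By \eqref{eq:trace} and \eqref{eq:Gamma}, the stretch at $y \in Q$ makes the norm of $du(y)$ at most $e^{2\lambda} = e^{200\eps}$, and later stretches can only decrease it. This proves \eqref{eq:progress}.
\end{proof}

\section{Plan of the Proof of Theorem~\ref{thm:main}}

Let $g$ be the given metric. Repeating Proposition~\ref{prop:step}, we will lengthen all paths that cannot be shortened efficiently. The result is a metric $h$ with $\D(h,t) \ge 1$ in which all paths, up to an arbitrarily large prescribed length, are $(g,R)$-tethered for a fixed $R$. Theorem~\ref{thm:width} covers $M$ with low multiplicity by sets of bounded $h$-diameter. There are only finitely many classes of tethers for $g$, and this will force every path in such a set to be tethered, whatever its length. Then Theorem~\ref{thm:criterion}, proved independently in Section~\ref{sec:criterion}, applies to $g$.

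We first fix conventions. We parametrize paths on $[0,1]$ with constant speed, and topologize them by uniform convergence together with convergence of length. This is the $H^1$ topology, and the resulting space $\mathcal P$ of unparametrized paths does not depend on the metric. Concatenation is continuous and associative on $\mathcal P$. For nearby points, $[p,q]$ is the minimizing segment. We use the following moves without comment.
\begin{itemize}
\item A backtrack $\alpha\bar\alpha$ can be cancelled, and a path in a small convex ball can be straightened to a segment, without increasing length.
\item If $\alpha\bar\beta$ is $\sim_R$ to a constant, then $\alpha \sim_{R+|\beta|} \beta$, by way of $\alpha\bar\beta\beta$.
\item Uniformly close paths $\alpha$ and $\beta$ are connected by the paths $\alpha|_{[0,s]}\,[\alpha(s),\beta(s)]\,\beta|_{[s,1]}$. We call this \emph{sliding the rung}.
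\end{itemize}

The plan relies on two elementary lemmas.

\begin{lemma}
\label{lem:tethers}
\begin{enumerate}
\item[(a)] Two $R$-systems along $\gamma$ that start with the same tether end with $\sim_{3R}$ tethers. After refinement, an $R$-system read backwards is an $R$-system along $\bar\gamma$.
\item[(b)] If two paths are homotopic with fixed endpoints through $R$-tethered paths, then their final tethers are $\sim_{3R}$.
\item[(c)] There is $N = N(g,R)$ such that the loops shorter than $R$ at any point fall into at most $N$ classes under $\sim_{3R}$.
\item[(d)] If every path of $h$-length less than $R'$ is $(g,R)$-tethered, then every $(h,R')$-tethered path is $(g,3R)$-tethered.
\end{enumerate}
\end{lemma}

\begin{lemma}
\label{lem:neighborhood}
Every path $\gamma$ lies in a connected open set $O$ with free fundamental group and the following property. If a loop $\alpha$ at $\gamma(0)$ is null-homotopic in $O$, then $\alpha$ is $\sim_R$ to a constant in $M$ for every $R > |\alpha|$.
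\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tethers}]
A system is refined at $\gamma_i = \gamma_i'\gamma_i''$ by inserting the tether $\theta_{i-1}\gamma_i'$. So we may assume that the two systems $\theta_i$ and $\theta_i'$ use the same subdivision. Then
\[
\theta_i\bar\theta_i' \sim_{2R} \theta_{i-1}\gamma_i\bar\gamma_i\bar\theta_{i-1}' \sim_{2R} \theta_{i-1}\bar\theta_{i-1}'.
\]
Thus $\theta_m\bar\theta_m'$ is $\sim_{2R}$ to a constant, and $\theta_m \sim_{3R} \theta_m'$. All lengths occurring in a given system and its refinements are below $R$ by a definite margin. If the pieces are shorter than this margin, then $\theta_i\bar\gamma_i \sim_R \theta_{i-1}$. This proves (a).

For (b), it suffices to compare a fixed $R$-tethered path with any $R$-tethered path that has the same endpoints and is closer to it than this margin. Repeat the argument for (a) with a rung inserted between $\theta_i$ and $\bar\theta_i'$, and slide the rung instead of cancelling $\gamma_i\bar\gamma_i$. Part (c) follows from the Arzel\`a--Ascoli theorem and sliding the rung.

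For (d), let $\theta_i$ be an $(h,R')$-system along $\gamma$ with $\theta_0$ constant. Each $\theta_{i-1}\gamma_i$ is $(g,R)$-tethered. This gives a $(g,R)$-system along $\gamma_i$ from a final tether of $\theta_{i-1}$ to a final tether of $\theta_{i-1}\gamma_i$. By (b), the latter is $\sim_{3R}$ to every final tether of $\theta_i$. So these systems can be joined into a $(g,3R)$-system along $\gamma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:neighborhood}]
Triangulate $M$ smoothly so that each $n$-simplex $\sigma$ lies in a small convex ball $B_\sigma$. Since $\gamma$ is Lipschitz, a generic small perturbation makes the $(n-2)$-skeleton disjoint from $\gamma$ and puts $\gamma(0)$ in the interior of an $n$-simplex. Let $O$ be the complement of that skeleton. It is homotopy equivalent to the dual graph.

With an arbitrarily small increase in length, make $\alpha$ piecewise smooth and transverse to the facets. The simplices it visits form a closed edge path in the dual graph, which can be reduced to a point by deleting backtracks $\sigma,\sigma',\sigma$. We follow this reduction, always keeping the arc that belongs to a visit of $\sigma$ inside $B_\sigma$. At a backtrack, the arc of $\sigma'$ has both ends on $\sigma \cap \sigma'$. Straighten it in $B_{\sigma'}$. The resulting segment lies in $B_\sigma$, so the three arcs merge into one. At the end the loop lies in one convex ball and can be contracted. None of these moves increases length.
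\end{proof}

\section{Main Result}

We begin by assembling many small steps into one definite enlargement.

\begin{proposition}
\label{prop:round}
Suppose that $t_0 \ge T$ and $\D(h_0,t_0) \ge \kappa + t_0^2$ for a constant $\kappa$. Then there are $h_1 \ge h_0$ and $t_1 \ge t_0$ with $\D(h_1,t_1) \ge \kappa + t_1^2/4$ and the following property. Every path of $h_1$-length at most $36$ is $\sim_{180}$, with respect to $h_0$, to a path of $h_0$-length at most $3$.
\end{proposition}

\begin{proof}
Unless stated otherwise, we measure with $h_0$. Cover $M$ by finitely many small closed convex balls $B_i$ with centers $p_i$ and radii less than $\frac1{10}$. For a path $\gamma$ from $B_i$ to $B_j$ put $\hat\gamma = [p_i,\gamma(0)]\,\gamma\,[\gamma(1),p_j]$. Let $\mathcal B_{ij}$ be the set of 36-Lipschitz maps $\gamma : [0,1] \to M$ from $B_i$ to $B_j$ for which $\hat\gamma$ is not $\sim_{144}$ to any path of length at most 2. Call these paths \emph{bad}. A path of length at most 36 that is not bad is $\sim_{180}$ to a path of length at most 3. So it suffices to make all bad paths longer than 36.

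Sliding the rung shows that $\mathcal B_{ij}$ is closed under uniform limits, so it is compact. Given $\gamma \in \mathcal B_{ij}$, take $O$ from Lemma~\ref{lem:neighborhood} and a lift $\tilde\gamma$ to $\tilde O$. Take $\delta > 0$ so small that the $2\delta$-balls centered on $\gamma$ are convex and lie in $O$. Let $Q \subset \tilde O$ be the closed $\delta$-neighborhood of $\tilde\gamma$. Let $E_0$ consist of the points within $\delta$ of $\tilde\gamma(0)$ that lie over $B_i$, and let $E_1$ consist of the points within $\delta$ of $\tilde\gamma(1)$ that lie over $B_j$. Then:
\begin{enumerate}
\item[(i)] every path in $\mathcal B_{ij}$ that is $\delta$-close to $\gamma$ lifts to a path in $Q$ from $E_0$ to $E_1$;
\item[(ii)] every path in $\tilde O$ from $E_0$ to $E_1$ of length at most 36 projects to a path $\alpha \in \mathcal B_{ij}$.
\end{enumerate}
To see (ii), note that $\alpha$, $\gamma$ and two short segments form a loop that is null-homotopic in $O$. So $\hat\alpha \sim_{144} \hat\gamma$ by Lemma~\ref{lem:neighborhood}. In particular $E_0$ and $E_1$ are at distance at least $1.8$ in $\tilde O$. Smoothing a distance function \cite{GW}, we find $\rho$ with $|d\rho|_{h_0} \le A$ and $\min_{E_1}\rho - \max_{E_0}\rho \ge A$.

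Finitely many of the $\delta$-neighborhoods in (i) cover all the sets $\mathcal B_{ij}$. Fix them, and take $\eps$ smaller than each corresponding $\eps_0$ of Proposition~\ref{prop:step}.

Suppose that we have reached a pair $(h,t)$ for which all bad paths have $h$-length at least $\ell$, where $0 \le \ell \le 36$. Consider one of the chosen neighborhoods. By (ii) and $h \ge h_0$, the $h$-distance from $E_0$ to $E_1$ in $\tilde O$ is at least $\ell$. Smoothing a truncated distance function, we find $f_0$ with
\[
|f_0| \le 40, \qquad |df_0|_h \le 1, \qquad \min_{E_1}f_0 - \max_{E_0}f_0 \ge \ell - \eps.
\]
Apply Proposition~\ref{prop:step}. By (i) and \eqref{eq:progress}, each path of this neighborhood now has length at least
\[
e^{-200\eps}\big(\ell + (A-5)\eps\big) \ge \ell + \eps,
\]
because $200 \cdot 36 < A - 6$ and $\eps$ is small. No length has decreased. Treating the chosen neighborhoods in turn therefore raises the lower bound from $\ell$ to $\ell + \eps$.

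Starting from $\ell = 0$, we pass 36 after $O(1/\eps)$ applications of Proposition~\ref{prop:step}. Call the result $(h_1,t_1)$, and add up the inequalities \eqref{eq:loss}. Every intermediate weight is at most $t_1$. The drops in trace add up to at most $\tr_{h_0}h_0 = n$. The terms $\eps^{3/2}$ add up to $O(\eps^{1/2})$, which is at most $\frac14$ for small $\eps$. Hence $\D(h_1,t_1) - t_1^2 \ge \kappa - \frac34t_1^2$.
\end{proof}

This enlargement can be repeated at larger and larger scales.

\begin{lemma}
\label{lem:iteration}
Let $\Scal_g \ge 1 + T^2$ and $R = 1080$. For every $L > 0$ there is a pair $(h,t)$ with $\D(h,t) \ge 1$ such that every path of $h$-length at most $L$ is $(g,R)$-tethered.
\end{lemma}

\begin{proof}
In the situation of Proposition~\ref{prop:round}, cut a path of $h_1$-length less than $2R$ into 60 pieces of $h_1$-length at most 36, and shorten them one at a time. This shows that the path is $(h_0,360)$-tethered. By Lemma~\ref{lem:tethers}(d), every $(h_1,2R)$-tethered path is $(h_0,R)$-tethered. Also $\D(h_1/4,t_1) \ge 4\kappa + t_1^2$, so the proposition applies again to $(h_1/4,t_1)$.

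Starting from $(g,T)$ and $\kappa = 1$, after $m$ rounds we obtain $(g_m,t_m)$ with $\D(g_m,t_m) \ge 4^m$, such that $(g_m,R)$-tethered paths are $(g,R)$-tethered. Every path of $g_m$-length less than $R$ is $(g_m,R)$-tethered. Take $h = 4^mg_m$ and $t = t_m$, with $2^mR > L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $n \ge 4$, by taking the product with a large flat 2-torus if necessary. Rescale $g$ so that $\Scal_g \ge 1 + T^2$. Let $R = 1080$, let $N = N(g,R)$ be as in Lemma~\ref{lem:tethers}(c), and let $D = C_n + 1$. Apply Lemma~\ref{lem:iteration} with $L = (N+1)(2D+1)$.

The positive function $v = e^{-t/2}$ satisfies $-4\Delta_hv + \Scal_h v = \D(h,t)\,v \ge v$. So $h$ satisfies the hypothesis of Theorem~\ref{thm:width}. Pulling back the open stars of a fine subdivision of the target, we get an open cover of $M$ of multiplicity at most $n-1$ by sets of $h$-diameter at most $D$. Let $\gamma$ be a path in one of these sets. We will show that $\gamma$ is $9R$-tethered. From here on, tethers refer to $g$.

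Let $S$ be the set of loops at $\gamma(0)$ of $h$-length at most $2D+1$. For $m \le N+1$, all products of $m$ loops from $S$ are $R$-tethered. Let $\mathcal C_m$ be the set of $\sim_{3R}$ classes of their final tethers. These sets increase with $m$ and have at most $N$ elements, so $\mathcal C_m = \mathcal C_{m+1}$ for some $m \le N$.

It follows by induction that every product of loops from $S$ is $3R$-tethered, with a final tether that is also a final $R$-tether of some product $\alpha$ of $m$ such loops. Indeed, to append $\sigma \in S$, take an $R$-system for $\alpha\sigma$. Switch to it at the end of $\alpha$, using Lemma~\ref{lem:tethers}(a), and follow it along $\sigma$. Then switch once more, using $\mathcal C_{m+1} = \mathcal C_m$.

Now cut $\gamma$ into pieces $\gamma_1, \dots, \gamma_l$ of $h$-length at most 1. Let $\alpha_i$ be a path of $h$-length at most $D$ from $\gamma(0)$ to the end of $\gamma_i$. The loop
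\[
\gamma_1\,\bar\alpha_1\alpha_1\,\gamma_2\,\bar\alpha_2\alpha_2 \dotsm \gamma_l\,\bar\alpha_l
\]
is a product of loops from $S$, so it is $3R$-tethered. Consider the tethers just before and just after an excursion $\bar\alpha_i\alpha_i$. Both are reached by $3R$-systems along $\alpha_i$ from the tether in the middle of the excursion, so they are $\sim_{9R}$ by Lemma~\ref{lem:tethers}(a). Omitting the excursions shows that $\gamma$ is $9R$-tethered.

Theorem~\ref{thm:criterion} gives a closed geodesic of length at most $54(4n+3)R$. In the original scale its length is at most $54(4n+3)R\sqrt{1+T^2} \le Cn^{5/2}$.
\end{proof}

\section{Closed Geodesics from Tethered Covers}
\label{sec:criterion}

To prove Theorem~\ref{thm:criterion}, we first choose tethers consistently on a finite covering of each member of the cover.

\begin{lemma}
\label{lem:finite}
Let $U \subset M$ be connected and open, let $p \in U$, and suppose that every path in $U$ is $R$-tethered. Then there are a finite covering $\pi : \tilde U \to U$ and paths $\theta_y$ from $p$ to $\pi(y)$, for $y \in \tilde U$, such that $|\theta_y| < R$ and
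\[
\theta_y\,[\pi(y),\pi(y')] \sim_{9R} \theta_{y'} \qquad \text{for all $y'$ sufficiently near $y$.}
\]
\end{lemma}

\begin{proof}
Choose a final tether $c(\alpha)$ for each path $\alpha$ in $U$. A product $\alpha\beta\gamma$ has a $3R$-system from the constant tether to $c(\alpha)c(\beta)c(\gamma)$. So Lemma~\ref{lem:tethers}(a) gives
\begin{equation}
\label{eq:product}
c(\alpha\beta\gamma) \sim_{9R} c(\alpha)c(\beta)c(\gamma).
\end{equation}
Take the quotient of $\pi_1(U,p)$ by the relations $[\beta] = [\beta']$ for all loops with $c(\beta) \sim_{3R} c(\beta')$. It is finite by Lemma~\ref{lem:tethers}(c). Let $\tilde U$ be the corresponding based covering, and put $\theta_y = c(\alpha)$ for any path $\alpha$ from $p$ whose lift ends at $y$.

Two choices of $\alpha$ are related by a finite sequence of homotopies in $U$ and replacements of a subloop $\beta$ by $\beta'$ as above. By Lemma~\ref{lem:tethers}(b) and \eqref{eq:product}, each of these moves preserves the $\sim_{9R}$ class of the final tether. So that class depends only on $y$. For $y'$ near $y$, the path $\theta_y[\pi(y),\pi(y')]$ is a final tether of $\alpha[\pi(y),\pi(y')]$, which proves the lemma.
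\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
The hypothesis lifts to the orientation cover, so we may assume that $M$ is oriented. Put $L = 6(4n+3)R$, and suppose for a contradiction that $\scg(M) > L$. All chains have real coefficients.

\emph{Step 1: a retraction.} The energy on the space of $H^1$ loops satisfies the Palais--Smale condition, and its gradient flow commutes with rotation of the parameter \cite[Chapter 1]{Klingenberg}. So in a fixed time the flow makes all constant speed loops of length at most $L$ as short as we like. Average the resulting loop in a Euclidean embedding of $M$, and project the average to $M$. This defines a continuous map $r$ from the closed paths in $\mathcal P$ of length at most $L$ to $M$. It sends each constant loop to its value, and
\begin{equation}
\label{eq:cyclic}
r(\alpha\beta) = r(\beta\alpha).
\end{equation}

\emph{Step 2: two covers.} We may assume that the given cover $\{U_i\}$ is finite and that its members are connected. Let $Y_1$ be the disjoint union of the coverings $\tilde U_i$ from Lemma~\ref{lem:finite}. Let $Y_0$ be the disjoint union of finitely many open balls of a very small radius $\delta$ that cover $M$. For $y \in Y_0$, let $\theta_y$ be the radial segment from the center of its ball. Put $Y = Y_0 \sqcup Y_1$. The initial points of the $\theta_y$ form a finite set $\Pi$.

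For $y, y' \in Y$ over the same point of $M$, the $\sim_{10R}$ class of $\theta_y\bar\theta_{y'}$ is locally constant in $(y,y')$. Choose a representative $\gamma_{yy'}$ of length less than $2R$ that is constant on each component of the fiber product. For three points over the same point of $M$, cancelling $\bar\theta_{y'}\theta_{y'}$ shows that $\gamma_{yy'}\gamma_{y'y''} \sim_{12R} \gamma_{yy''}$. Choose such homotopies $H_{yy'y''}$, again locally constant. They are singular 1-simplices in $\mathcal P$, with
\[
\partial H_{yy'y''} = \gamma_{yy''} - \gamma_{yy'}\gamma_{y'y''}.
\]
When all the indices lie in $Y_0$, we take all these paths to have length $O(\delta)$.

Choose smooth compactly supported functions $\psi^0$ on $Y_0$ and $\psi^1$ on $Y_1$ such that the squares of each sum to 1 over every point of $M$. We take $\psi^1 = \phi_i/\sqrt{d_i}$ on $\tilde U_i$, where $d_i$ is the degree of the covering, $\phi_i \in C_c^\infty(U_i)$ and $\sum\phi_i^2 = 1$. Over $M \times I$, with $I = [0,\frac\pi2]$, put
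\[
\psi_y = \psi^0(y)\cos\tau + \psi^1(y)\sin\tau, \qquad \tau \in I.
\]
Then $\sum\psi_y^2 = 1$ on each fiber.

\emph{Step 3: an algebra with a trace.} Let $\mathcal C$ be the singular chain complex of the space of paths with endpoints in $\Pi$. The shuffle product followed by concatenation makes $\mathcal C$ a differential graded algebra, in which products of non-composable paths are zero. Locally on $M \times I$, let $\mathcal A$ be the algebra of matrices indexed by the sheets of $Y$, with entries in $\Omega^*(M \times I) \otimes \mathcal C$. We grade it by form degree minus chain degree. Its differential is $D = d + \partial$, with the usual signs.

If the entries of a matrix involve only paths of length at most $L$, sum its diagonal entries, discard the non-closed paths and apply $r$. This gives a map $\tr$ to $\Omega^*(M \times I) \otimes C_*(M)$ that commutes with $D$. It vanishes on graded commutators, by \eqref{eq:cyclic} and the graded symmetry of the shuffle product. It does not depend on the numbering of the sheets, so the traces below are globally defined. Define elements of $\mathcal A$ of degrees $0$ and $-1$ by
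\[
E_{yy'} = \psi_y\psi_{y'}\,\gamma_{yy'}, \qquad W_{yy''} = \sum_{y'}\psi_y\psi_{y'}^2\psi_{y''}\,H_{yy'y''}.
\]
Then $\partial E = 0$ and $\partial W = E - E^2$.

Let $\R[z]$ be the free associative algebra on a generator of degree 1, with $Dz = -z^2$. Thus $Dz^i = -z^{i+1}$ for odd $i$, and $Dz^i = 0$ for even $i$. In the graded tensor product $\mathcal A \otimes \R[z]$, consider the elements whose coefficient of $z^i$ involves only paths of length at most $6iR$, for every $i$. They form a differential graded subalgebra. Put $m = 2n+1$, and on this subalgebra let $\Tr$ be $\tr$ of the coefficient of $z^{2m+1}$. It is defined because $6(2m+1)R = L$. Since $2m+1$ is odd, $\Tr$ commutes with $D$ and vanishes on graded commutators.

\emph{Step 4: a Chern--Simons form.} The element $a = Ez + Wz^2$ of the subalgebra has degree 1, and $Da = dE\,z + (dW - E^2)z^2$. Put
\[
\Theta_s = s\,Da + s^2a^2, \qquad \Phi = (m+1)\int_0^1 \Tr(a\,\Theta_s^m)\,ds.
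\]
The Bianchi identity $D\Theta_s + s[a,\Theta_s] = 0$ gives $\frac{d}{ds}\Tr(\Theta_s^{m+1}) = (m+1)D\Tr(a\,\Theta_s^m)$. Hence $D\Phi = \Tr(\Theta_1^{m+1})$, where
\[
\Theta_1 = dE\,z + dW\,z^2 + (WE - EW)z^3 + W^2z^4.
\]
Suppose that a monomial contributing to $\Tr(\Theta_1^{m+1})$ uses these four terms $m_1, \dots, m_4$ times. Then $\sum m_i = m+1$ and $\sum i\,m_i = 2m+1$, so $m_1 = m_3 + 2m_4 + 1$. Its form degree is therefore
\[
m_1 + m_2 > \frac{m+1}{2} = \dim(M \times I),
\]
and it vanishes. So $D\Phi = 0$.

The form $\Phi$ has total degree 0. Write $\Phi = \sum\Phi_i$ with $\Phi_i \in \Omega^i(M \times I) \otimes C_i(M)$. Then $d\Phi_i = \pm\partial\Phi_{i+1}$, with signs that depend only on $i$. By Stokes' theorem, the singular chains
\[
Z_\tau = \int_{M \times \{\tau\}}\Phi_n
\]
are cycles, and they are all homologous.

\emph{Step 5: the two ends.} At $\tau = \frac\pi2$, each term of $\Phi_n$ contains a wedge product of $n$ of the forms $d\phi_i$. At most $n$ of the $U_i$ contain a given point, and the corresponding differentials satisfy the nontrivial relation $\sum\phi_i\,d\phi_i = 0$. So $Z_{\pi/2} = 0$.

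At $\tau = 0$, take a fine smooth triangulation of $M$. With suitable signs, $\sigma \mapsto \pm\int_\sigma\Phi_{\dim\sigma}$ is a chain map from its simplicial chains to $C_*(M)$. Only $Y_0$ contributes, so the loops that occur over a point $x$ have length $O(n\delta)$ and pass within $\delta$ of $x$. For small $\delta$, the map $r$ sends them close to $x$. So the image of each simplex is supported close to that simplex. In degree 0,
\[
\Phi_0 = c\,\tr(E^{2m+1}), \qquad c = (m+1)\int_0^1 (s^2 - s)^m\,ds \ne 0.
\]
The coefficients of the 0-chain $\tr(E^{2m+1})$ add up to $(\sum\psi_y^2)^{2m+1} = 1$. By induction over the skeleta, filling cycles inside small convex balls, our chain map is chain homotopic to $c$ times the inclusion. Thus $[Z_0] = \pm c[M] \ne 0$, which contradicts $Z_{\pi/2} = 0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
L.~Guth proved that the Urysohn $(n-1)$-width of $M$ is at most a dimensional multiple of $\vol(M)^{1/n}$ \cite{Guth}. So for a suitable $c(n)$, there is an open cover of multiplicity at most $n$ by sets of diameter at most $D = \frac13c(n)\vol(M)^{1/n}$. Cut a path $\gamma$ in one of these sets into pieces $\gamma_i$ of length at most $D$. Let $\theta_0$ be constant, and let $\theta_i$ be a minimizing geodesic from $\gamma(0)$ to the end of $\gamma_i$. The loop $\theta_{i-1}\gamma_i\bar\theta_i$ has length at most $3D$, so $\theta_{i-1}\gamma_i \sim_{S+D} \theta_i$. The hypothesis forces $S > 3D$. Hence $\gamma$ is $2S$-tethered, and Theorem~\ref{thm:criterion} applies.
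\end{proof}

\end{document}
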